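\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\intr{\int_{\R^N}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}

\begin{document}
\title[On the repulsive Hartree equation]
{On the repulsive Hartree equation: modified scattering for data of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the large time behavior of the solutions of
$$ i\partial_t u+\frac12\Delta u=\left(|u|^2\star\frac1{|x|}\right)u,$$
where $u(0)\in H^1(\R^N)$, $|x|u(0)\in L^2(\R^N)$ and $N\geq2$. No smallness or symmetry is assumed, and mixed states are allowed. Every solution is shown to be asymptotic in $H^1$ to a free wave corrected by Dollard's logarithmic phase. The proof rests on lower bounds for the Coulomb energy. The rate that we obtain in $L^2$ is logarithmic in general, and a power of $t$ for radial data in $\R^3$.
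\end{abstract}

\maketitle

\section{Introduction}

In the mean field approximation, a gas of electrons which feel only their mutual repulsion is described by the Hartree system:
$$ i\partial_t u_k+\frac12\Delta u_k=\left(\rho\star\frac1{|x|}\right)u_k,\qquad \rho=\sum_k|u_k|^2.$$
The occupation numbers and the coupling constant have been absorbed in the normalization of the orbitals $u_k$. In $\R^3$ this is the Schr\"odinger-Poisson system, see \cite{brezzi,castella,izl}. If we regard $u=(u_k)$ as a function with values in $\ell^2$, it takes the form:
\begin{equation}\label{hartree}
i\partial_t u+\frac12\Delta u=\left(|u|^2\star\frac1{|x|}\right)u,\qquad u(0)=u_0 .
\end{equation}
The scalar Hartree equation is the case of one orbital. We work in $\R^N$, $N\geq2$, with data in the space
$$\Sigma=\{u\in H^1(\R^N):\ |x|u\in L^2(\R^N)\}.$$

The solutions of \eqref{hartree} are global and disperse. For the kernel $|x|^{-\gamma}$ with $1<\gamma<\min\{4,N\}$, each of them approaches a free wave in $L^2$, see \cite{ht}. For the Coulomb kernel this is false \cite{glassey,ht}. As in the linear theory of Dollard \cite{dollard}, one expects instead that $u(t)$ behaves like $S(t)u_+$ for some $u_+$, where
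\begin{equation}\label{dollard}
\widehat{S(t)u_+}(\xi)=e^{-\frac i2t|\xi|^2-i\phi_+(\xi)\log t}\,\hat u_+(\xi),\qquad \phi_+=|\hat u_+|^2\star\frac1{|x|}.
\end{equation}

This picture has been confirmed in two situations. In the first one, $u_+$ is given and a solution with that behavior is constructed. This was done by Ginibre and Ozawa \cite{go} for small $u_+$, and in \cite{gv2,nakanishi} without restriction on the size. In the second one, $u_0$ is given and is small in a weighted Sobolev space. This is the theorem of Hayashi and Naumkin \cite{hn}; see \cite{kp} for another proof and \cite{ny} for mixed states. For large $u_0$, the results that we know are decay estimates, at rates slower than the linear one \cite{ho,izl,soler}.

Does every solution have an asymptotic state in the sense of \eqref{dollard}? This is the completeness half of the scattering problem. To our knowledge it has remained open, even for one radial orbital in $\R^3$. In this paper we give an affirmative answer.

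It is convenient to follow the spreading of the wave by writing
\begin{equation}\label{change}
u(t,x)=(it)^{-N/2}e^{i\frac{|x|^2}{2t}}\,v\left(t,\frac xt\right).
\end{equation}
The new unknown solves:
\begin{equation}\label{eqv}
i\partial_tv+\frac1{2t^2}\Delta v=\frac1t\,\phi\,v,\qquad \phi=|v|^2\star\frac1{|x|}.
\end{equation}
The small data theory keeps $v$ bounded in $L^\infty$. For large data no such bound is available, and $\|\nabla v\|_{L^2}$ is only known to be $O(\sqrt t)$. What does stay bounded is $D(|v|^2)$, where
$$D(\rho)=\intr\intr\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy$$
is the Coulomb energy.

We exploit this bound by means of an idea of Ruiz \cite{ruiz}. In his study of the stationary Schr\"odinger-Poisson-Slater problem, he showed that the Coulomb energy controls a weighted norm of the charge, and that this control is especially strong for radial functions. His method is to discard all the interactions except those within one scale, and then to sum over the scales; see \cite{bgmmv,mmvs} for later developments. Here the method is used to control the potential and its gradient. For $\ell>0$ define
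$$k_\ell(x)=\begin{cases}\dfrac{3\ell^2-|x|^2}{2\ell^3}&\mbox{if }|x|\le\ell,\\[2mm] \dfrac1{|x|}&\mbox{if }|x|>\ell,\end{cases}
\qquad\quad [\zeta]=\sup_{x\in\R^N,\ r>0}\ \frac1{r^2}\int_{B(x,r)}|\zeta|^2 .$$

\begin{theorem}\label{teolb}
Let $\rho\in L^1(\R^N)$ be nonnegative, $\phi=\rho\star\frac1{|x|}$ and $\phi^\ell=\rho\star k_\ell$. For any $\ell>0$ and any $\zeta\in L^2(\R^N)$ with $0<[\zeta]<\infty$,
$$D(\rho)\geq\frac1{40\,[\zeta]}\intr\left(\frac{(\phi-\phi^\ell)^2}{\ell}+\ell\,|\nabla\phi^\ell|^2\right)|\zeta|^2\,dx .$$
\end{theorem}

A second lower bound, Lemma \ref{approx}, shows that a function of finite Coulomb energy is close in $L^2$ to a function $\zeta$ for which $[\zeta]$ is not too large. The two estimates lead to our main result.

\begin{theorem}\label{teomain}
Let $N\geq2$, $u_0\in\Sigma$, and let $u$ be the solution of \eqref{hartree}. There exists a unique $u_+\in L^2(\R^N)$ such that $\|u(t)-S(t)u_+\|_{L^2}\to0$ as $t\to+\infty$. Moreover, for $t\geq3$,
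\begin{equation}\label{rate}
\|u(t)-S(t)u_+\|_{L^2}+\big\|v(t)-e^{-i\phi_+\log t}\,\hat u_+\big\|_{L^2}\leq\frac C{(\log t)^{1/7}},
\end{equation}
where $C$ depends only on $N$ and on an upper bound for $\|u_0\|_\Sigma$.
\end{theorem}

In particular, the momentum density $|\hat u(t)|^2$ and the rescaled position density $t^N|u(t,t\,\cdot)|^2$ converge in $L^1$ to the same function. Negative times are covered by conjugation.

The proof starts from the duality argument of Tsutsumi and Yajima \cite{ty} for short range problems, in which the solution at a late time is tested against the solution at an earlier time. As in \cite{hn}, the long range term is removed by a phase. The difficulty is to estimate the gradient of that phase on the support of the test function, and this is where the lower bounds enter.

The convergence also takes place in the energy space. For short range power nonlinearities, the analogous improvement is due to Burq, Georgiev, Tzvetkov and Visciglia \cite{bgtv}.

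\begin{theorem}\label{teoH1}
In Theorem \ref{teomain} we have $u_+\in H^1(\R^N)$, $D(|\hat u_+|^2)\le C$, and
$$\|u_+\|_{L^2}=\|u_0\|_{L^2},\qquad\|\nabla u_+\|_{L^2}^2=\|\nabla u_0\|_{L^2}^2+D(|u_0|^2).$$
Furthermore, $\|u(t)-S(t)u_+\|_{H^1}\to0$ as $t\to+\infty$, and the map $u_0\mapsto u_+$ is continuous from $\Sigma$ to $H^1(\R^N)$.
\end{theorem}

A radial charge creates a large field only near the origin, where the Coulomb energy allows little mass. This gives a much better rate.

\begin{theorem}\label{teorad}
Assume that $N=3$ and that $|u(t)|^2$ is radial for all $t$, as happens if $u_0$ is radial. Then \eqref{rate} holds with $Ct^{-1/50}$ on the right-hand side.
\end{theorem}

We do not claim that these rates are optimal. Two properties known for small data are not proved here: the pointwise decay $\|u(t)\|_{L^\infty}=O(t^{-N/2})$, and the injectivity of $u_0\mapsto u_+$.

Section 2 fixes the notation and collects the a priori bounds. The lower bounds for the Coulomb energy, among them Theorem \ref{teolb}, are the subject of Section 3. Theorems \ref{teomain} and \ref{teoH1} are proved in Section 4, and Theorem \ref{teorad} in Section 5.

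\section{Preliminaries}

The following conventions are in force from now on.

\begin{itemize}
\item Wave functions take values in $\ell^2$, and $|\cdot|$ is the norm of $\ell^2$. Since $|\nabla|g||\le|\nabla g|$, the inequalities of Sobolev and Hardy apply to them.

\item $\|\cdot\|$ is the norm of $L^2(\R^N)$, and $(f,g)=\int\bar f\cdot g$. The same bracket denotes the duality between $H^1$ and $H^{-1}$.

\item $j_g=\Im(\bar g\cdot\nabla g)$ is the current of $g$, so that $|j_g|\le|g||\nabla g|$.

\item $\hat g(\xi)=(2\pi)^{-N/2}\int e^{-ix\cdot\xi}g(x)\,dx$, and $U(t)=e^{it\Delta/2}$.

\item Constants depend only on $N$ and on an upper bound for $\|u_0\|_\Sigma$. In Section 3 they depend only on $N$.
\end{itemize}

The material of this section is classical, see \cite{cazenave,gv1}. We indicate the proofs in order to make clear that the number of orbitals plays no role.

\begin{proposition}\label{wp}
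For $u_0\in\Sigma$, problem \eqref{hartree} has a unique solution $u\in C(\R;\Sigma)$, which depends continuously on $u_0$. The mass $\|u\|^2$ and the energy $\mathcal E=\|\nabla u\|^2+D(|u|^2)$ are conserved, and $\|u(1)\|_\Sigma\le C$.
\end{proposition}

\begin{proof}
For $f,g\in H^1$, the function $V=(\bar f\cdot g)\star\frac1{|x|}$ is bounded, by the inequalities of H\"older and Sobolev. If $N\geq3$, Hardy's inequality gives $\nabla V\in L^\infty$. If $N=2$, the Hardy-Littlewood-Sobolev inequality gives $\nabla V\in L^4$. All these norms are at most $C\|f\|_{H^1}\|g\|_{H^1}$. Hence the nonlinearity is a bounded trilinear map on $H^1$ and on $\Sigma$, and the contraction principle provides local solutions.

The conservation laws follow from the computations in the next two proofs, made with constant coefficients. They imply $\|\nabla u(t)\|^2\le\mathcal E$. The equation satisfied by $xu$ then gives $\|xu(t)\|\le\|xu_0\|+|t|\sqrt{\mathcal E}$. So the solution is global and $\|u(1)\|_\Sigma\le C$.
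\end{proof}

\begin{lemma}\label{linear}
Let $I\subset(0,+\infty)$ be an interval and, for $t\in I$, let $V(t)$ be real, bounded and weakly differentiable. Assume that $g$ and $Vg$ belong to $C(I;H^1)$, and that
$$i\partial_tg+\frac1{2t^2}\Delta g=\frac1tVg.$$
Then, for any real $\psi\in W^{1,\infty}(\R^N)$,
\begin{equation}\label{ident}
\frac d{dt}\intr\psi|g|^2=\frac1{t^2}\intr\nabla\psi\cdot j_g,\qquad
\frac d{dt}\|\nabla g\|^2=-\frac2t\intr\nabla V\cdot j_g .
\end{equation}
In particular, for $t\le s$,
\begin{equation}\label{leak}
\big|\,\|\psi g(s)\|-\|\psi g(t)\|\,\big|\le\|\nabla\psi\|_{L^\infty}\int_t^s\|\nabla g(\sigma)\|\,\frac{d\sigma}{\sigma^2}.
\end{equation}
\end{lemma}

\begin{proof}
We have $g\in C^1(I;H^{-1})$, and the first derivative equals $2\Re(\psi g,\partial_tg)$. For the second one, note that $f=U(1/t)g$ satisfies $i\partial_tf=t^{-1}U(1/t)(Vg)$. Therefore $f\in C^1(I;H^1)$, and the derivative of $\|\nabla g\|^2=\|\nabla f\|^2$ is $\frac2t\Im(\nabla g,\nabla(Vg))$. Expanding both expressions gives \eqref{ident}. Estimate \eqref{leak} follows from the first identity applied to $\psi^2$.
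\end{proof}

Let $v$ be defined by \eqref{change} for $t\geq1$, and set $\rho=|v|^2$. The explicit kernel of $U(t)$ shows that
\begin{equation}\label{fourier}
e^{\frac i2t|\xi|^2}\,\hat u(t)=U(1/t)\,v(t).
\end{equation}
The function $v$ belongs to $C([1,+\infty);H^1)$ and solves \eqref{eqv}. The next statement is the pseudo-conformal law of \cite{gv1}.

\begin{proposition}\label{pc}
There exists a constant $H>0$ such that, for all $t\geq1$,
\begin{equation}\label{bounds}
\|v(t)\|^2\le H,\quad D(\rho(t))\le H,\quad\|\nabla v(t)\|^2\le Ht,\quad\int_1^\infty\|\nabla v(s)\|^2\,\frac{ds}{s^2}\le H .
\end{equation}
\end{proposition}

\begin{proof}
We can write
$$D(\rho(s))-D(\rho(t))=\Re\Big(\big(\phi(s)+\phi(t)\big)\big(v(s)+v(t)\big),\ v(s)-v(t)\Big),$$
where the first entry is continuous in $H^1$. Thus
$$\frac d{dt}D(\rho)=4\Re(\phi v,\partial_tv)=\frac2{t^2}\intr\nabla\phi\cdot j_v .$$
Together with \eqref{ident}, this yields
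$$\frac d{dt}\left(\frac{\|\nabla v\|^2}t+D(\rho)\right)=-\frac{\|\nabla v\|^2}{t^2}.$$
It remains to integrate from $t=1$ and to use Proposition \ref{wp}.
\end{proof}

\section{Lower bounds for the Coulomb energy}

Let $\rho\geq0$ be integrable, and let $m(x,r)=\int_{B(x,r)}\rho$. Following \cite{ruiz}, we keep in $D(\rho)$ only the interactions at one scale:
\begin{equation}\label{onescale}
D(\rho)\geq\frac1{2r}\iint_{|y-z|<2r}\rho(y)\rho(z)\,dy\,dz\geq\frac{m(x,r)^2}{2r}.
\end{equation}
The scales will be put together by means of two bounds on the kernel, both immediate from its definition:
\begin{equation}\label{kernel}
0\le\frac1{|x|}-k_\ell(x)\le\int_0^\ell\mathbf 1_{\{|x|<r\}}\frac{dr}{r^2},\qquad|\nabla k_\ell(x)|\le2\int_\ell^\infty\mathbf 1_{\{|x|<r\}}\frac{dr}{r^3}.
\end{equation}

\begin{proof}[{\bf Proof of Theorem \ref{teolb}}]
The balls $B(y,r)$ and $B(z,r)$ meet only if $|y-z|<2r$. By Fubini's theorem and \eqref{onescale},
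$$\intr m(x,r)^2|\zeta(x)|^2\,dx=\iint\rho(y)\rho(z)\left(\int_{B(y,r)\cap B(z,r)}|\zeta|^2\right)dy\,dz\le2\,[\zeta]\,r^3D(\rho).$$
According to \eqref{kernel},
$$0\le\phi-\phi^\ell\le\int_0^\ell m(\cdot,r)\,\frac{dr}{r^2},\qquad|\nabla\phi^\ell|\le2\int_\ell^\infty m(\cdot,r)\,\frac{dr}{r^3}.$$
Set $B=\sqrt{2[\zeta]D(\rho)}$. Minkowski's inequality gives
$$\|(\phi-\phi^\ell)\zeta\|\le B\int_0^\ell\frac{dr}{r^{1/2}}=2B\sqrt\ell,\qquad\|\zeta\nabla\phi^\ell\|\le2B\int_\ell^\infty\frac{dr}{r^{3/2}}=\frac{4B}{\sqrt\ell}.$$
Hence the integral in the statement is at most $20B^2$.
\end{proof}

We now produce functions $\zeta$ to which Theorem \ref{teolb} can be applied. To do so we restrict the charge to the set where its own potential is bounded, a standard device in potential theory (see \cite[Chapter 8]{mattila}).

\begin{lemma}\label{approx}
Let $v\in H^1(\R^N)$, $N\geq2$, and take $\theta>0$ and $\kappa>0$ with $\kappa\geq\|\nabla v\|$. There exists $\zeta\in H^1(\R^N)$ such that $\|\zeta\|\le\|v\|$ and
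$$\|v-\zeta\|\le2\theta,\qquad\|\nabla\zeta\|\le C\kappa,\qquad[\zeta]\le C\,\frac{\kappa\,D(|v|^2)}{\theta^3}.$$
\end{lemma}

\begin{proof}
We may assume that $v\neq0$. Define
$$\phi=|v|^2\star\frac1{|x|},\qquad\Lambda=\frac{D(|v|^2)}{\theta^2},\qquad F=\{\phi\le\Lambda\},\qquad\nu=\mathbf 1_F|v|^2 .$$
Since $\int\phi|v|^2=D(|v|^2)$, we have $\|v-\mathbf 1_Fv\|\le\theta$. If a ball of radius $r$ contains a point $y\in F$, the integral of $|v|^2$ over it is at most $2r\phi(y)$. Therefore
\begin{equation}\label{frostman}
\int_{B(x,r)}\nu\le2\Lambda r\qquad\mbox{for all }x\in\R^N,\ r>0 .
\end{equation}

Fix a nonnegative $\eta\in C_0^\infty(B(0,1))$ with integral $1$. Let $h=\theta/\kappa$, $\eta_h=h^{-N}\eta(\cdot/h)$ and
$$\zeta=\eta_h\star(\mathbf 1_Fv)=\eta_h\star v-\eta_h\star(v-\mathbf 1_Fv).$$
Clearly $\|\zeta\|\le\|v\|$. The second expression shows that
$$\|v-\zeta\|\le h\|\nabla v\|+\theta\le2\theta,\qquad\|\nabla\zeta\|\le\|\nabla v\|+C\theta/h\le C\kappa .$$

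By Jensen's inequality, $|\zeta|^2\le\eta_h\star\nu$. For $r\geq h$, \eqref{frostman} gives
$$\int_{B(x,r)}|\zeta|^2\le2\Lambda r\le\frac{2\Lambda}h\,r^2 .$$
It also gives $|\zeta|^2\le C\Lambda h^{1-N}$ at every point. So, for $r\le h$,
$$\int_{B(x,r)}|\zeta|^2\le C\Lambda h\left(\frac rh\right)^N\le\frac{C\Lambda}h\,r^2,$$
because $N\geq2$. Thus $[\zeta]\le C\Lambda/h$, which is the last assertion.
\end{proof}

\begin{remark}
For $N\geq3$, Hardy's inequality gives $[v]\le C\|\nabla v\|^2$. Lemma \ref{approx} replaces the square by the first power, at the cost of an error in $L^2$. This gain is just what is needed below: $\|\nabla v(T)\|$ may be almost as large as $\sqrt T$, and our argument requires $[\zeta]$ to be at most about $\sqrt T$.
\end{remark}

\section{The general case}

In this section we prove Theorems \ref{teomain} and \ref{teoH1}. We write $\phi^\ell(s)=\rho(s)\star k_\ell$.

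The first task is to identify the limit potential. By \eqref{bounds} we have $\|j_v(s)\|_{L^1}\le H\sqrt s$. Then \eqref{ident} shows that $\int\psi\rho(s)$ has a limit as $s\to+\infty$, for every $\psi\in W^{1,\infty}$. Hence $\rho(s)$ converges, against continuous functions that vanish at infinity, to a nonnegative measure $\rho_+$ of mass at most $H$. We do not know yet that $\rho_+$ is a function. Define
$$\phi_+=\rho_+\star\frac1{|x|}\in L^1_{loc}(\R^N),\qquad z(s)=e^{i\phi_+\log s}\,v(s).$$

\begin{lemma}\label{potential}
Let $s\geq3$, $\ell\in[s^{-1},s^{-1/2}]$ and $\|\zeta\|^2\le H$. Then
$$\intr|\phi_+-\phi^\ell(s)|\,|\zeta|^2\,dx\le C\,(1+[\zeta])\,\frac{\log s}{\sqrt s}.$$
\end{lemma}

\begin{proof}
Let $\phi_+^\ell=\rho_+\star k_\ell$. By \eqref{kernel} and Fubini's theorem,
$$\intr|\phi_+-\phi_+^\ell|\,|\zeta|^2\le H\,[\zeta]\,\ell .$$
Next we take $\psi=k_\ell(x-\cdot)$ in \eqref{ident} and obtain
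$$|\phi_+^\ell(x)-\phi^\ell(s,x)|\le\int_s^\infty\intr|\nabla k_\ell(x-y)|\,|j_v(\sigma,y)|\,dy\,\frac{d\sigma}{\sigma^2}.$$
Using \eqref{kernel} again, we have for every $y$:
$$\intr|\nabla k_\ell(x-y)|\,|\zeta(x)|^2\,dx\le2\int_\ell^\infty\min\{[\zeta]r^2,H\}\,\frac{dr}{r^3}\le2\,[\zeta]\log s+H .$$
Since $\int_s^\infty\sigma^{-2}\|j_v(\sigma)\|_{L^1}\,d\sigma\le2H/\sqrt s$, the lemma follows.
\end{proof}

The test function will be chosen at a time $T$ near which the gradient is small. We measure this by
$$G(T)=\frac{\|\nabla v(T)\|^2}T+\int_T^\infty\frac{\|\nabla v(s)\|^2}s\left(\frac Ts\right)^{1/4}\frac{ds}s .$$
From \eqref{bounds} and Fubini's theorem,
\begin{equation}\label{G}
G(T)\le5H,\qquad\int_1^\infty G(T)\,\frac{dT}T\le5H .
\end{equation}
The following estimate is the core of the paper. It will be used in the radial case too.

\begin{proposition}\label{key}
Let $t\geq3$, $T\in[1,t]$ and $\e\in[t^{-1/2},1]$, and assume that $G(T)\le10H\e^2$. Let $\zeta\in H^1(\R^N)$ satisfy $\|\zeta\|^2\le H$ and $[\zeta]<\infty$, and set
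$$a=\frac{\|\nabla\zeta\|}{\sqrt T}+\left(\frac{[\zeta]}{\e\sqrt T}\right)^{1/2}.$$
Then, for all $s\geq t$,
\begin{multline}\label{keyest}
\|z(s)-z(t)\|^2+\|U(1/t)v(t)-v(t)\|^2\\
\le C\left(\|v(T)-\zeta\|^2+\e a+a^2\sqrt{\frac Tt}+(1+[\zeta])\frac{\log t}{\sqrt t}\right).
\end{multline}
\end{proposition}

\begin{proof}
For $\sigma\geq T$ define
$$\ell(\sigma)=\frac\e{\sqrt\sigma},\qquad\Theta(\sigma)=\int_T^\sigma\phi^{\ell(\tau)}(\tau)\,\frac{d\tau}\tau,\qquad\zeta_\sigma=e^{-i\Theta(\sigma)}\zeta .$$
The maps $\ell\mapsto k_\ell\in W^{1,\infty}$ and $\tau\mapsto\rho(\tau)\in L^1$ are continuous. Hence $\sigma\mapsto\zeta_\sigma$ is of class $C^1$ with values in $H^1$. Note that $|\zeta_\sigma|=|\zeta|$.

Since $D(\rho(\sigma))\le H$, Theorem \ref{teolb} gives
\begin{equation}\label{hi}
\big\|\big(\phi(\sigma)-\phi^{\ell(\sigma)}(\sigma)\big)\zeta\big\|\le C\sqrt{[\zeta]\,\ell(\sigma)}\le C\e a\left(\frac T\sigma\right)^{1/4},
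\end{equation}
and also
$$\big\|\zeta\nabla\phi^{\ell(\sigma)}(\sigma)\big\|\le C\sqrt{[\zeta]/\ell(\sigma)}\le Ca\sqrt T\left(\frac\sigma T\right)^{1/4}.$$
Integrating the last bound against $d\sigma/\sigma$, we get
\begin{equation}\label{lo}
\|\nabla\zeta_\sigma\|\le\|\nabla\zeta\|+\|\zeta\nabla\Theta(\sigma)\|\le Ca\sqrt T\left(\frac\sigma T\right)^{1/4}.
\end{equation}

\medskip\noindent{\bf Claim:} For every $s\geq T$, $\ \|v(s)-\zeta_s\|^2\le\|v(T)-\zeta\|^2+C\e a$.

\medskip
The norms of $v(\sigma)$ and $\zeta_\sigma$ do not depend on $\sigma$, so only their scalar product has to be followed. By \eqref{eqv},
$$\frac d{d\sigma}(\zeta_\sigma,v)=-\frac i{2\sigma^2}(\nabla\zeta_\sigma,\nabla v)-\frac i\sigma\big((\phi-\phi^{\ell(\sigma)})\zeta_\sigma,v\big).$$
In view of \eqref{hi}, the integral over $(T,+\infty)$ of the modulus of the last term is at most $C\e a$. For the other term we use \eqref{lo} and the Cauchy-Schwarz inequality:
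$$\int_T^\infty\|\nabla\zeta_\sigma\|\,\|\nabla v(\sigma)\|\,\frac{d\sigma}{\sigma^2}\le Ca\int_T^\infty\frac{\|\nabla v(\sigma)\|}{\sqrt\sigma}\left(\frac T\sigma\right)^{1/4}\frac{d\sigma}\sigma\le Ca\sqrt{G(T)}\le C\e a .$$
This proves the claim.

\medskip
Now let $s\geq t$. We have
$$\|z(s)-z(t)\|\le\|v(s)-\zeta_s\|+\|v(t)-\zeta_t\|+\|(e^{i\omega}-1)\zeta\|,$$
where
$$\omega=\int_t^s\big(\phi_+-\phi^{\ell(\sigma)}(\sigma)\big)\,\frac{d\sigma}\sigma .$$
For $\sigma\geq t$ we have $\ell(\sigma)\in[\sigma^{-1},\sigma^{-1/2}]$, because $t^{-1/2}\le\e\le1$. From $|e^{i\omega}-1|^2\le2|\omega|$ and Lemma \ref{potential},
$$\|(e^{i\omega}-1)\zeta\|^2\le C(1+[\zeta])\int_t^\infty\frac{\log\sigma}{\sigma^{3/2}}\,d\sigma\le C(1+[\zeta])\frac{\log t}{\sqrt t}.$$
Together with the claim, this bounds the first term of \eqref{keyest}.

Finally, Plancherel's theorem gives $\|U(1/t)g-g\|\le t^{-1/2}\|\nabla g\|$ for $g\in H^1$. Taking $g=\zeta_t$ and recalling \eqref{lo},
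$$\|U(1/t)v(t)-v(t)\|\le2\|v(t)-\zeta_t\|+Ca\left(\frac Tt\right)^{1/4}.$$
Another application of the claim finishes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{teomain}}]
Fix $t\geq3$ and let $\e=(\log t)^{-1/2}$, which lies in $[t^{-1/2},1]$. By \eqref{G}, there exists $T\in[1,\sqrt t\,]$ with $G(T)\le10H\e^2$. We apply Lemma \ref{approx} to $v(T)$ with
$$\kappa=\e\sqrt{10HT},\qquad\theta=\e^{2/7}.$$
The resulting function satisfies $\|\zeta\|^2\le H$ and
$$\|v(T)-\zeta\|\le2\e^{2/7},\qquad\|\nabla\zeta\|\le C\e\sqrt T,\qquad[\zeta]\le C\e^{1/7}\sqrt T .$$
So $a\le C\e^{-3/7}$, and the right-hand side of \eqref{keyest} is at most
$$C\left(\e^{4/7}+\e^{-6/7}t^{-1/4}+t^{-1/4}\log t\right)\le C(\log t)^{-2/7}.$$

It follows that $z(s)$ has a limit in $L^2$ as $s\to+\infty$. We call it $\hat u_+$. Then
\begin{equation}\label{conclusion}
\|z(t)-\hat u_+\|+\|U(1/t)v(t)-v(t)\|\le C(\log t)^{-1/7}.
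\end{equation}
Since $\rho(s)=|z(s)|^2\to|\hat u_+|^2$ in $L^1$, we have $\rho_+=|\hat u_+|^2$. Thus $\phi_+$ is the function that appears in \eqref{dollard}. By \eqref{fourier},
$$\|u(t)-S(t)u_+\|=\big\|U(1/t)v(t)-e^{-i\phi_+\log t}\,\hat u_+\big\|,$$
and so \eqref{conclusion} implies \eqref{rate}.

It remains to prove uniqueness. If $u_+$ is any asymptotic state, then $|\hat u_+|$ is the limit of $|\hat u(t)|$. This determines $\phi_+$ and the unitary operators $S(t)$. Then $u_+$ is the limit of $S(t)^{-1}u(t)$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{teoH1}}]
The identity for the mass is a consequence of \eqref{rate}. The bound on $D(|\hat u_+|^2)$ follows from \eqref{bounds} and Fatou's lemma.

By \eqref{change} we have $D(|u(t)|^2)=D(\rho(t))/t$, which tends to zero. Hence $\|\nabla u(t)\|^2\to\mathcal E$. Again by \eqref{change},
$$\|\nabla u(t)\|=\|ixv(t)+t^{-1}\nabla v(t)\|,$$
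and therefore $\|xv(t)\|^2\to\mathcal E$. Now we use \eqref{leak} with $\psi=\min\{|x|,R\}$. Letting first $s\to+\infty$ and then $R\to+\infty$, we find that $x\hat u_+\in L^2$ and
$$\big|\,\|x\hat u_+\|-\|xv(t)\|\,\big|\le Ct^{-1/2}.$$
So $\|\nabla u_+\|^2=\mathcal E$. The functions $S(t)^{-1}u(t)$ converge to $u_+$ in $L^2$, and their $H^1$ norms converge to that of $u_+$. Hence they converge in $H^1$, where $S(t)$ is an isometry.

To prove continuity, let $u_0^n\to u_0$ in $\Sigma$. For fixed $t$ we have $v^n(t)\to v(t)$ in $L^2$, and the constant in \eqref{rate} does not depend on $n$. Thus
$$\limsup_{n\to\infty}\big\|\,|\hat u_+^n|-|\hat u_+|\,\big\|\le C(\log t)^{-1/7}$$
for all $t\geq3$, so that $|\hat u_+^n|^2\to|\hat u_+|^2$ in $L^1$. It follows that $\phi_+^n\to\phi_+$ in $L^1_{loc}$. By dominated convergence, $z^n(t)\to z(t)$ in $L^2$ for fixed $t$. Using \eqref{rate} once more we obtain $u_+^n\to u_+$ in $L^2$. The energy identity shows that the $H^1$ norms converge, and the proof is complete.
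\end{proof}

\begin{remark}
Let $\gamma_u=\sum_k|u_k\rangle\langle u_k|$ be the density matrix of $u$. The trace norm of $\gamma_u-\gamma_w$ is at most $(\|u\|+\|w\|)\|u-w\|$. Theorem \ref{teomain} therefore implies that
$$\operatorname{tr}\big|\gamma_{u(t)}-S(t)\gamma_{u_+}S(t)^*\big|\le C(\log t)^{-1/7}.$$
This applies to every nonnegative initial density matrix, of finite or infinite rank, with finite mass, kinetic energy and variance.
\end{remark}

\begin{remark}
Since $D(|\hat u_+|^2)\le C$, the inequality of Ruiz \cite[Theorem 3.1]{ruiz} limits the concentration of the outgoing wave around any velocity $\xi_0$. For each $\alpha>1/2$,
$$\sup_{\xi_0\in\R^N}\intr\frac{|\hat u_+(\xi)|^2}{|\xi-\xi_0|^{1/2}\,(1+|\log|\xi-\xi_0||)^\alpha}\,d\xi<+\infty .$$
\end{remark}

\section{The radial case}

Here $N=3$ and $\rho(s)$ is radial. By Newton's theorem, $\phi(s)$ is a nonincreasing function of $r=|x|$, and $|\nabla\phi|=m(0,r)/r^2$. From \eqref{onescale} and \eqref{bounds} we deduce that
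\begin{equation}\label{radial}
\int_{B(0,r)}\rho(s)\le Cr^{1/2},\qquad|\nabla\phi(s,x)|\le C|x|^{-3/2},\qquad\phi(s,x)\le C|x|^{-1/2},
\end{equation}
uniformly in $s\geq1$. These bounds allow us to build a better test function than that of Lemma \ref{approx}. We remove the mass near the origin at an early time, and let the rest evolve in a potential which is flat near the origin.

\begin{proof}[{\bf Proof of Theorem \ref{teorad}}]
Fix $t\geq3$ and define
$$\tau=t^{5/12},\qquad h=t^{-1/12},\qquad V(s,x)=\phi\big(s,\max\{|x|,h\}\big).$$
Then $V$ is continuous in $s$ with values in $W^{1,\infty}$, and
$$\|\nabla V(s)\|_{L^\infty}\le Ch^{-3/2},\qquad0\le\phi-V\le\phi\,\mathbf 1_{B(0,h)} .$$
Take two functions $\chi,\psi:\R^3\to[0,1]$ with Lipschitz constant $1/h$, as follows. The function $\chi$ vanishes in $B(0,2h)$ and equals $1$ outside $B(0,3h)$. The function $\psi$ equals $1$ in $B(0,h)$ and vanishes outside $B(0,2h)$. Let $g\in C([\tau,t];H^1)$ be the solution of the linear problem
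$$i\partial_sg+\frac1{2s^2}\Delta g=\frac1sVg,\qquad g(\tau)=\chi v(\tau).$$

We have $\|g(s)\|^2\le H$. By \eqref{ident} and \eqref{bounds}, for $s\in[\tau,t]$,
\begin{equation}\label{gradg}
\|\nabla g(s)\|\le C\big(\tau^{1/2}+h^{-1}+h^{-3/2}\log t\big)\le Ct^{5/24}.
\end{equation}
Since $\psi g(\tau)=0$, estimate \eqref{leak} shows that little mass returns to the origin:
$$\|\psi g(s)\|\le Ch^{-1}\tau^{-1}t^{5/24}=Ct^{-1/8}.$$
Then \eqref{radial} and the inequalities of H\"older and Hardy give
$$\int_{B(0,h)}\phi|g|^2\le C\left\|\frac g{|x|}\right\|^{1/2}\|\psi g\|^{3/2}\le Ct^{5/48}\,t^{-3/16}=Ct^{-1/12}.$$

We now compare $g$ with $v$. From the two equations,
$$\left|\frac d{ds}(g,v)\right|=\frac1s\big|\big((\phi-V)g,v\big)\big|\le\frac{\sqrt{D(\rho(s))}}s\left(\int_{B(0,h)}\phi|g|^2\right)^{1/2}\le\frac Cs\,t^{-1/24}.$$
At the initial time, \eqref{radial} yields $\|v(\tau)-g(\tau)\|^2\le Ch^{1/2}=Ct^{-1/24}$. The norms of $v$ and $g$ being constant, we conclude that
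$$\|v(t)-g(t)\|^2\le Ct^{-1/24}\log t .$$

Finally we apply Proposition \ref{key} with $T=t$, $\e=1$ and $\zeta=g(t)$. The condition on $G$ holds by \eqref{G}. Hardy's inequality and \eqref{gradg} give $[\zeta]\le4\|\nabla\zeta\|^2\le Ct^{5/12}$, and so $a\le Ct^{-1/24}$. The right-hand side of \eqref{keyest} is therefore at most
$$Ct^{-1/24}\log t\le Ct^{-1/25}.$$
Letting $s\to+\infty$, we obtain \eqref{conclusion} with $Ct^{-1/50}$ on the right. As before, this implies the corresponding version of \eqref{rate}.
\end{proof}

\begin{remark}
Radial symmetry has been used only through \eqref{radial}. We do not know whether a power rate holds for all data in $\Sigma$.
\end{remark}

\end{document}
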